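\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\numberwithin{equation}{section}

\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\SR}{SR}
\DeclareMathOperator{\card}{card}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\NN}{\mathcal N}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Systolic area via minimal fundamental domains]
{Systolic area of groups via minimal fundamental domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

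\begin{abstract}
We show that the number of unfree factors of groups of systolic area at
most~$T$ is $\exp(\Theta(T\log^3T))$. This answers a question of
M.~Gromov up to the constant in the exponent. We also show that every
$2$-complex with unfree fundamental group satisfies
$\sys^2\le2\area$, which halves the best constant previously known.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

By a complex we mean a finite connected simplicial complex. Logarithms
are natural.

The systole $\sys(X)$ of a $2$-complex~$X$ with a piecewise flat metric
is the length of its shortest noncontractible loop. The \emph{systolic
area} and the \emph{systolic ratio} of a finitely presentable group~$G$
are
\[
\sigma(G)=\inf\frac{\area(X)}{\sys(X)^2},\qquad \SR(G)=\sigma(G)^{-1},
\]
where $X$ runs over the piecewise flat $2$-complexes with fundamental
group~$G$. Allowing piecewise smooth metrics does not change the
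infimum, see \cite[\S1]{RS}. Free groups have zero systolic area. We
study how small $\sigma(G)$ can be for the other groups, and how many
groups satisfy $\sigma(G)\le T$.

\medskip
The first problem goes back to Gromov \cite[6.7.A]{Gr1}, who proved that
$\SR(G)\le10^4$ for every unfree group. The constant was lowered to~$12$
by Katz, Rudyak and Sabourau~\cite{KRS}, and to $16/\pi$ by Rudyak and
Sabourau~\cite{RS}. To our knowledge, the best general bound so far is
\begin{equation}\label{eq:four}
\SR(G)\le4,
\end{equation}
see \cite{KKSSW} and the account in~\cite{Bo}; the method of
Nabutovsky~\cite{Na} leads to the same constant. Borghini~\cite{Bo}
obtained $\SR(G)\le2$ when some subgroup of~$G$ has two classes in
$H^1(\,\cdot\,;\Z/2\Z)$ with nonzero cup product. This hypothesis
excludes, for instance, all finite groups of odd order.

\medskip
The second problem was posed by Gromov in \cite[p.~337]{Gr2}. Since
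$\sigma(G*\Z)\le\sigma(G)$, free factors have to be discarded. By
Grushko's theorem, $G=F_p*H$, where $F_p$ is free of rank~$p$ and $H$ has
no free factor isomorphic to~$\Z$. The integer~$p$ and the isomorphism
class of~$H$ depend only on~$G$. As in~\cite{RS}, they are called the
\emph{Grushko free index} and the \emph{unfree factor} of~$G$. Let
$\NN(T)$ be the number of unfree factors of groups with $\sigma(G)\le T$.
Let $\NN_0(T)\le\NN(T)$ be the number of isomorphism classes of groups of
zero Grushko free index with $\sigma(G)\le T$.

Rudyak and Sabourau~\cite{RS} proved that $\log\NN(T)=O(T^3)$. The best
estimates we know of are those of Babenko, Balacheff and
Bulteau~\cite{BBB}:
\begin{equation}\label{eq:BBB}
cT\le\log\NN_0(T)\le T\exp\big(C\sqrt{\log T}\big)
\end{equation}
for large~$T$. Our first result improves both sides of~\eqref{eq:BBB} and
closes the gap between them.

\begin{theorem}\label{th:count}
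For all sufficiently large~$T$,
\[
10^{-5}\,T\log^3T\le\log\NN_0(T)\le\log\NN(T)\le600\,T\log^3T.
\]
\end{theorem}

The upper bound in~\eqref{eq:BBB} comes from the \emph{simplicial
complexity}~$\kappa(G)$, the least number of triangles in a $2$-complex
with fundamental group~$G$. It is shown in~\cite{BBB} that
$\kappa\le\sigma\exp(O(\sqrt{\log\sigma}))$ for groups of zero Grushko
free index and large systolic area. We obtain the optimal order, for all
groups.

\begin{theorem}\label{th:kappa}
Every finitely presentable group satisfies
\[
\kappa(G)\le3264\,\sigma(G)\log^2\big(1+1000\,\sigma(G)\big).
\]
\end{theorem}

The analogous bound for the first real Betti number of a group of zero
Grushko free index is due to Balacheff, Parlier and
Sabourau~\cite[Theorem~7.2]{BPS}.

The same tools improve~\eqref{eq:four} and remove the hypothesis from
Borghini's inequality.

\begin{theorem}\label{th:two}
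Every unfree finitely presentable group satisfies
\[
\SR(G)\le2.
\]
\end{theorem}

The round projective plane shows that the constant cannot be lower
than~$\pi/2$. Whether $\pi/2$ is the optimal value, as asked
in~\cite{RS}, is not settled here.

\medskip
The upper bounds rest on fundamental domains whose boundary has almost
minimal length. This is a form of the method of minimal separating sets
of Guth~\cite{Gu}, Papasoglu~\cite{Pa} and Nabutovsky~\cite{Na}.
Alpert~\cite{Al} used the zero-dimensional strata of such sets to bound
simplicial volume; see also~\cite{ABG}. We combine the method with the
region growing technique from the theory of graph
partitioning~\cite{LR,GVY}. The factor gained in Theorem~\ref{th:two}
comes from two further ingredients: a subcomplex on which the boundary of
a fundamental domain has no bridges, and an extremal choice of the center
of a ball. The lower bound in Theorem~\ref{th:count} follows the scheme
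of~\cite{BGLM}, which counts subgroups of a free group and tells them
apart by rigidity. The rigidity we use is that of line
patterns~\cite{CM}.

Section~\ref{sec:prelim} collects the topological facts we need.
Section~\ref{sec:label} introduces almost minimal fundamental domains, in
the form of labelings. They are used in Section~\ref{sec:ball} to find a
ball of large area, and in Section~\ref{sec:pres} to find a short
presentation. Section~\ref{sec:many} constructs many groups of small
systolic area. The three theorems are deduced in Section~\ref{sec:main}.
An approximation lemma is proved in the appendix.

\section{Topological preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim}--\ref{sec:pres}, $X$ is a piecewise flat
$2$-complex with nontrivial fundamental group~$G$, scaled so that
$\sys(X)=1$. We write $\wt X$ for the universal cover, and $\wt E$ for the
preimage in~$\wt X$ of a subset $E\subset X$. We call $E$
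\emph{inessential} if all its loops are contractible in~$X$, and
\emph{essential} otherwise.

Balls $B(x,r)$ are open. Every nontrivial element of~$G$ moves every point
of~$\wt X$ by at least~$1$. So, for $r\le\frac12$, the translates of a ball
of radius~$r$ in~$\wt X$ are disjoint, and the ball projects
homeomorphically onto a ball of radius~$r$ in~$X$, preserving lengths and
areas. In particular, the latter ball is inessential.

\begin{lemma}\label{lem:graph}
Let $W$ be a compact connected polyhedron and $Y\subset W$ a
subpolyhedron. The quotient of $\pi_1(W)$ by the normal subgroup generated
by the loops lying in~$Y$ or in $W\setminus Y$ is the fundamental group of
a finite graph~$\Lambda$. A simple loop meeting~$Y$ in exactly two points
is sent to the class of a closed edge path of length at most~$4$.
\end{lemma}

\begin{proof}
Let $U=W\setminus Y$ and let $V$ be an open regular neighborhood of~$Y$.
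Take the components of~$U$ and of~$V$ as the vertices of~$\Lambda$, and
the components of $U\cap V$ as its edges. Then $W$ is homotopy equivalent
to the double mapping cylinder of $U\leftarrow U\cap V\to V$, which is a
graph of spaces over~$\Lambda$. By van Kampen's theorem, killing the
fundamental groups of the vertex spaces leaves $\pi_1(\Lambda)$. Since $V$
deformation retracts onto~$Y$, this is the first assertion. A loop as in
the second assertion consists of four arcs lying alternately in~$U$ and
in~$V$.
\end{proof}

We will use Stallings' theorem~\cite{St}: a finitely generated group~$G$
such that $H^2(G;M)=0$ for every $\Z G$-module~$M$ is free. For an oriented
triangle~$\Delta$, let $\mathbf 1_\Delta$ be the $2$-cochain equal to~$1$
on~$\Delta$ and to~$0$ on the other triangles.

\begin{proposition}\label{prop:core}
If $G$ is unfree, then $X$ has a subcomplex~$Z$, containing the
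$1$-skeleton, such that
\begin{enumerate}
\item[(i)] the homomorphism $\pi_1(Z)\to G$ does not factor through a free
group;
\item[(ii)] there is no triangle~$\Delta$ of~$\wt Z$ for which
$\mathbf 1_\Delta$ is the coboundary of a finitely supported integral
$1$-cochain on~$\wt Z$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a module~$M$ and a nonzero class $\alpha\in H^2(G;M)$. A $K(G,1)$
is obtained from~$X$ by attaching cells of dimension at least~$3$, so
$\alpha$ restricts nontrivially to~$X$. Let $Z$ be minimal among the
subcomplexes that contain the $1$-skeleton and satisfy $\alpha|_Z\ne0$.

If (i) failed, the map $Z\to K(G,1)$ would factor up to homotopy through a
graph, and $\alpha|_Z$ would vanish.

Suppose that $\delta\theta=\mathbf 1_\Delta$ with $\theta$ finitely
supported. By minimality, $\alpha$ vanishes once the image of~$\Delta$ is
removed from~$Z$. Hence $\alpha|_Z$ is represented by an equivariant
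$M$-valued cochain~$c$ on~$\wt Z$ supported on the orbit of~$\Delta$. The
formula
\[
b(e)=\sum_{g\in G}\theta(g^{-1}e)\;g\,c(\Delta)
\]
defines an equivariant $1$-cochain with $\delta b=c$. Thus $\alpha|_Z=0$,
a contradiction.
\end{proof}

\section{Almost minimal labelings}\label{sec:label}

In this section, $Z$ is any subcomplex of~$X$ containing the $1$-skeleton.
Distances and balls are always those of $X$ or~$\wt X$.

\begin{definition}\label{def:label}
A \emph{labeling} of~$Z$ consists of a finite piecewise linear graph
$Y\subset Z$, called the \emph{interface}, and a locally constant map
$u:\wt Z\setminus\wt Y\to G$ with $u(gz)=g\,u(z)$. We require each point
$z\in\wt Y$ to be of one of the following types.
\begin{enumerate}
\item[(a)] The point is interior to a triangle. Near~$z$, the graph
$\wt Y$ is an arc, and its two sides carry distinct labels.
\item[(b)] The point is interior to a triangle. Near~$z$, the graph
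$\wt Y$ is a tripod, and the three sectors carry distinct labels.
\item[(c)] The point is interior to an edge. Near~$z$, the graph $\wt Y$
consists of~$z$ and one segment entering each triangle of~$\wt Z$ that
contains the edge. The two sides carry distinct labels.
\end{enumerate}
Points of type~(a), and their images in~$Y$, are called \emph{regular}.
All but finitely many points of~$Y$ are regular.
\end{definition}

Labelings exist: label the vertices of~$\wt Z$ equivariantly, and extend
each label over the star of the vertex in the barycentric subdivision. A
labeling is \emph{$\eps$-minimal} if the length of its interface is
within~$\eps$ of the infimum over all labelings of~$Z$.

The set $Z\setminus Y$ is inessential. Indeed, a loop in it lifts to a
path from some $z$ to~$gz$ along which $u$ is constant, so $g=1$.

For $h\in G$, let $Y_h\subset\wt Y$ be the boundary of the fundamental
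domain $u^{-1}(h)$. It is a finite graph, because each orbit of cells
of~$\wt Y$ has at most three cells adjacent to the label~$h$. For $h\ne k$,
put $Y_{hk}=Y_h\cap Y_k$.

\medskip
Let $f:X\to\R$ be affine on the simplices of a linear subdivision. We say
that a level set $\{f=t\}$ is \emph{transverse} to~$Y$ if it avoids the
vertices of the subdivision and meets~$Y$ in finitely many points, all
interior to triangles of~$X$, near each of which the two graphs are arcs
crossing each other. This holds for all but finitely many~$t$.

\begin{lemma}\label{lem:surgery}
Suppose that $\{f=t\}$ is transverse to~$Y$ and that $\{f\le t\}$ lies in a
ball of radius~$\frac12$. Lift this ball to~$\wt X$, and let $D$ and $S$ be
the corresponding lifts of $Z\cap\{f\le t\}$ and $Z\cap\{f=t\}$. Each of
the following operations, extended equivariantly, produces a labeling:
\begin{enumerate}
\item[(1)] giving a fixed label~$h$ to all of $D\setminus S$;
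\item[(2)] replacing the label~$h$ by a label $k\neq h$ in $D\setminus S$.
\end{enumerate}
If the original labeling is $\eps$-minimal, then
\begin{equation}\label{eq:surgery}
\length(\wt Y\cap D)+\length(Y_{hk}\cap D)\le\length(S)+2\eps .
\end{equation}
\end{lemma}

\begin{proof}
The translates of~$D$ are disjoint, so the operations are well defined. In
the new interface we keep only the points near which at least two labels
occur. Away from $S\cap\wt Y$, these points are visibly of type (a), (b)
or~(c). A point of $S\cap\wt Y$ is surrounded by four sectors. After either
operation, two adjacent sectors carry the same label, so the point is of
type (a) or~(b).

Let $s$ be the length of the part of~$S$ where $u=h$. Operation~(1) erases
the interface inside~$D$ and adds length $\length(S)-s$. Operation~(2)
erases $Y_{hk}$ inside~$D$ and adds length~$s$. By $\eps$-minimality,
\[
\length(\wt Y\cap D)\le\length(S)-s+\eps,\qquad
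\length(Y_{hk}\cap D)\le s+\eps .
\]
The sum of these inequalities is~\eqref{eq:surgery}.
\end{proof}

\begin{proposition}\label{prop:area}
Consider an $\eps$-minimal labeling, a point $x\in\wt X$ and two distinct
labels $h,k$. For every $R\le\frac12$,
\[
\area B(x,R)\ge\int_0^R\Big(\length\big(\wt Y\cap B(x,r)\big)
+\length\big(Y_{hk}\cap B(x,r)\big)\Big)\,dr-\eps .
\]
\end{proposition}

\begin{proof}
Denote the integrand by $m(r)$. Fix a small $\eta>0$, and let $f$ be the
approximation of the distance function from the image of~$x$ given by
Lemma~\ref{lem:PL}. For $\eta<t<R-\eta$, the set $\{f\le t\}$ lies between
the balls of radii $t-\eta$ and~$R$. By~\eqref{eq:surgery},
\[
m(t-\eta)\le\length\{f=t\}+2\eps
\]
for all but finitely many such~$t$. The coarea formula gives
\[
\int_0^{R-2\eta}m(r)\,dr\le\area B(x,R)+\eta+2\eps R.
\]
Now let $\eta$ tend to zero.
\end{proof}

\section{Complexes with unfree fundamental group}\label{sec:ball}

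Assume that $G$ is unfree. Let $Z$ be given by
Proposition~\ref{prop:core}, and fix an $\eps$-minimal labeling of~$Z$.
The connected components of the graphs~$Y_h$ are called \emph{faces}. A
regular point of~$\wt Y$ lies on two faces, one for each adjacent label.

\begin{lemma}\label{lem:bridge}
No face is disconnected by the removal of a regular point.
\end{lemma}

\begin{proof}
In each triangle of~$\wt Z$, the graph~$Y_h$ is a disjoint union of circles
and properly embedded arcs. We coorient them away from the label~$h$.
By~(c), these coorientations agree along the edges of~$\wt Z$.

Suppose that a regular point~$p$, in a triangle~$\Delta$, disconnects a
component of~$Y_h$. Let $Q$ be the closure of one of the two pieces. For an
oriented edge~$e$ of~$\wt Z$, let $\theta(e)$ be the algebraic intersection
number of $e$ with~$Q$. The cochain~$\theta$ is finitely supported. In
each triangle, $Q$ consists of circles and properly embedded arcs, which
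contribute zero to~$\delta\theta$. The only exception is one arc
in~$\Delta$, joining $p$ to~$\partial\Delta$. Hence
$\delta\theta=\pm\mathbf 1_\Delta$, contrary to
Proposition~\ref{prop:core}(ii).
\end{proof}

Let $d_Y$ be the intrinsic distance of the graph~$\wt Y$. It is at least
the distance of~$\wt X$.

Since $Z\setminus Y$ is inessential, Lemma~\ref{lem:graph} and
Proposition~\ref{prop:core}(i) show that $Y$ is essential. Take a shortest
loop of~$Y$ that is noncontractible in~$X$, and lift it to a unit speed
path $\gamma:\R\to\wt Y$. The length of the loop is at least~$1$, and no
subarc of it can be shortened in~$\wt Y$. Therefore
\begin{equation}\label{eq:geod}
d_Y\big(\gamma(s),\gamma(s')\big)=|s-s'|\qquad\text{whenever }|s-s'|\le1.
\end{equation}

\begin{definition}
The \emph{reach} of a regular point $z\in\wt Y$ is
\[
\tau(z)=\min_{\Phi}\ \max_{w\in\Phi}\ d_Y(z,w),
\]
where $\Phi$ runs over the two faces through~$z$.
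\end{definition}

The graphs~$Y_h$ are finite and are translates of one another, so $\tau$
is bounded. Let $\tau^*$ be its supremum over the regular points
of~$\gamma$. After a shift of the parameter, we may assume that
$x=\gamma(0)$ is regular and that $\tau(x)>\tau^*-\eps$. Let $h$ and~$k$ be
the labels adjacent to~$x$, and put
\[
\Sigma_\rho=\{z\in\wt Y\mid d_Y(x,z)=\rho\}.
\]

\begin{lemma}\label{lem:four}
For all but finitely many $\rho\in(0,\frac12)\setminus[\tau^*-\eps,\tau^*]$,
\[
\card\Sigma_\rho+\card(\Sigma_\rho\cap Y_{hk})\ge4 .
\]
\end{lemma}

\begin{proof}
Discarding finitely many values of~$\rho$, we may assume that
$\Sigma_\rho$ is a finite set of regular points, near each of which
$d_Y(x,\cdot)$ is strictly monotone along~$\wt Y$. A face meeting
$\Sigma_\rho$ in a single point would be disconnected by that point. So,
by Lemma~\ref{lem:bridge}, a face that meets~$\Sigma_\rho$ meets it at
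least twice.

Suppose that $\rho<\tau^*-\eps$. Then $\rho<\tau(x)$, so both faces
through~$x$ meet~$\Sigma_\rho$. Hence
\[
\card\Sigma_\rho+\card(\Sigma_\rho\cap Y_{hk})\ge
\card(\Sigma_\rho\cap Y_h)+\card(\Sigma_\rho\cap Y_k)\ge4 .
\]

Suppose now that $\rho>\tau^*$. We claim that $\card\Sigma_\rho\ge4$.
By~\eqref{eq:geod}, the points $p=\gamma(\rho)$ and $q=\gamma(-\rho)$ lie
in~$\Sigma_\rho$, and $d_Y(p,q)=2\rho$. If the claim fails, $\Sigma_\rho$
has at most one other point. Such a point is at $d_Y$-distance at
least~$\rho$ from one of $p$ and~$q$, say from~$p$. Thus every point of
$\Sigma_\rho\setminus\{p\}$ is at $d_Y$-distance at least~$\rho$ from~$p$.
Each of the two faces through~$p$ contains one of these points, so
$\tau(p)\ge\rho>\tau^*$. This is impossible, since $p$ is a regular point
of~$\gamma$.
\end{proof}

\begin{theorem}\label{th:ball}
Let $X$ be a piecewise flat $2$-complex with unfree fundamental group.
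There is a point $x_0\in X$ such that
\[
\area B(x_0,R)\ge2R^2\qquad\text{for all }R\le\tfrac12\sys(X).
\]
\end{theorem}

\begin{proof}
We keep the normalization and the notation above. The $d_Y$-ball of
radius~$r$ about~$x$ lies in $B(x,r)$. Integrating Lemma~\ref{lem:four}
over $\rho\in(0,r)$, we get
\[
\length\big(\wt Y\cap B(x,r)\big)+\length\big(Y_{hk}\cap B(x,r)\big)
\ge4r-4\eps
\]
for $r\le\frac12$. By Proposition~\ref{prop:area}, the image $x_\eps\in X$
of~$x$ satisfies
\[
\area B(x_\eps,R)\ge2R^2-3\eps\qquad\text{for all }R\le\tfrac12 .
\]
Let $x_0$ be the limit of the points~$x_\eps$ along some sequence
$\eps\to0$. For $R'<R$, the ball $B(x_0,R)$ eventually contains
$B(x_\eps,R')$, so its area is at least~$2R'^2$. Let $R'$ tend to~$R$.
\end{proof}

\section{Short presentations}\label{sec:pres}

We now take $Z=X$ and write $A=\area(X)$. No assumption is made on the
Grushko free index of~$G$.

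\begin{lemma}\label{lem:pres}
Let $Y$ be the interface of a labeling of~$X$, and let $P\subset Y$ be a
finite set of regular points such that $Y\setminus P$ is inessential. Then
$G$ has a finite presentation with $\card P$ relators, each of length at
most~$4$.
\end{lemma}

\begin{proof}
Remove from~$X$ a small open polygonal disk around each point of~$P$,
whose boundary meets~$Y$ in two points. The remaining polyhedron~$W$ is
connected, and $G$ is the quotient of $\pi_1(W)$ by the boundaries of the
disks. Both $Y\cap W$ and $W\setminus Y$ are inessential. So $\pi_1(W)\to G$
factors through the group $\pi_1(\Lambda)$ of Lemma~\ref{lem:graph}, and
$G$ is the quotient of $\pi_1(\Lambda)$ by $\card P$ closed edge paths of
length at most~$4$. Collapse a maximal tree of~$\Lambda$.
\end{proof}

The next lemma is the region growing argument of \cite{LR,GVY}.

\begin{lemma}\label{lem:grow}
Let $\mu$ be a Borel measure on~$X$ of total mass at most $M>0$, and let
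$f_1,\dots,f_m$ be continuous functions on~$X$. One can successively choose
$t_1,\dots,t_m\in(\frac18,\frac38)$ so that the functions
\[
v_i(t)=\mu\Big(\{f_i\le t\}\setminus\bigcup_{j<i}\{f_j\le t_j\}\Big)
\]
satisfy
\[
\sum_{i=1}^m v_i'(t_i)\le8M\log(1+m).
\]
Each $t_i$ can be chosen outside any null set, which may depend on the
previous choices.
\end{lemma}

\begin{proof}
Suppose that $t_1,\dots,t_{i-1}$ have been chosen. The function
$w=v_i+M/m$ is nondecreasing and takes values in $[M/m,\,M+M/m]$. Hence
\[
\int_{1/8}^{3/8}\frac{w'}{w}\le\log(1+m).
\]
So $w'\le4\log(1+m)\,w$ on a set of positive measure, in which we
pick~$t_i$. The numbers $v_i(t_i)$ are the measures of disjoint sets.
Therefore $\sum_i\big(v_i(t_i)+M/m\big)\le2M$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:points}
There are a labeling of~$X$ and a finite set~$P$ of regular points of its
interface~$Y$ such that $Y\setminus P$ is inessential and
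\[
\card P\le136\,A\log^2(1+1000A).
\]
\end{proposition}

\begin{proof}
Take an $\eps$-minimal labeling with $\eps=1/4000$. Let $Y^e$ be the union
of the essential components of~$Y$. If $Y^e$ is empty, take
$P=\emptyset$. Otherwise, choose a maximal family $y_1,\dots,y_m$ of
points of~$Y^e$ at mutual distances at least~$\frac1{10}$. The balls
$B(y_i,\frac1{10})$ cover~$Y^e$.

The component of~$Y$ through~$y_i$ is essential, so it leaves
$B(y_i,\frac12)$. Hence $\length(Y\cap B(y_i,r))\ge r$ for $r\le\frac12$.
By Proposition~\ref{prop:area}, each of the disjoint balls
$B(y_i,\frac1{20})$ has area at least $\frac1{800}-\eps=\frac1{1000}$. Thus
\begin{equation}\label{eq:m}
m\le1000A.
\end{equation}

\smallskip
We first bound the length of~$Y^e$. Let $f_i$ be the approximation of the
distance function from~$y_i$ given by Lemma~\ref{lem:PL} with
$\eta=1/1000$. Let $\mu$ be the measure of density
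$\max(1,|\nabla f_1|,\dots,|\nabla f_m|)$ with respect to area. Its mass is
at most $A+m\eta\le2A$. Apply Lemma~\ref{lem:grow}, and write
$D_i=\{f_i\le t_i\}$ and $S_i=\{f_i=t_i\}$. By avoiding null sets, we
arrange that $S_i$ is transverse to $Y\cup S_1\cup\dots\cup S_{i-1}$, and
that
\[
\length\Big(S_i\setminus\bigcup_{j<i}D_j\Big)\le v_i'(t_i).
\]
The latter holds for almost every~$t_i$ by the coarea formula. Note that
$B(y_i,\frac1{10})\subset D_i\subset B(y_i,\frac12)$.

The graphs $Y,S_1,\dots,S_m$ cross two at a time. So we may perform
operation~(1) of Lemma~\ref{lem:surgery} on $D_m,D_{m-1},\dots,D_1$, in
this order, with arbitrary labels. Up to finitely many points, the final
interface is contained in
\[
\Big(Y\setminus\bigcup_iD_i\Big)\cup
\bigcup_i\Big(S_i\setminus\bigcup_{j<i}D_j\Big).
\]
The sets~$D_i$ cover~$Y^e$, so $\eps$-minimality gives
\[
\length(Y^e)\le16A\log(1+m)+\eps\le17A\log(1+m).
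\]

\smallskip
We now cut~$Y^e$. Apply Lemma~\ref{lem:grow} again, this time to the length
measure of~$Y^e$ and to the distance functions from the points~$y_i$. Let
$C_i$ be the closed ball about~$y_i$ of the resulting radius~$t_i$. Let
$P_i$ be the set of points of $Y^e\setminus\bigcup_{j<i}C_j$ at distance
exactly~$t_i$ from~$y_i$. By avoiding null sets, we arrange that $P_i$
consists of regular points and, by the coarea inequality on~$Y^e$, that
$\card P_i\le v_i'(t_i)$. Then $P=\bigcup_iP_i$ satisfies
\[
\card P\le136\,A\log^2(1+m),
\]
and \eqref{eq:m} gives the stated bound.

Finally, let $Q$ be a component of $Y^e\setminus P$, and let $i$ be the
least index such that $Q$ meets~$C_i$. No point of~$Q$ is at distance~$t_i$
from~$y_i$, since such a point would lie in~$P_i$. Therefore $Q\subset C_i$,
and $Q$ is inessential.
\end{proof}

\begin{theorem}\label{th:pres}
Every finitely presentable group~$G$ has a finite presentation with at most
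\[
136\,\sigma(G)\log^2\big(1+1000\,\sigma(G)\big)
\]
relators, each of length at most~$4$.
\end{theorem}

\begin{proof}
We may assume that $G$ is nontrivial. By Lemma~\ref{lem:pres} and
Proposition~\ref{prop:points}, the least number of relators in such a
presentation is at most $136A\log^2(1+1000A)$ for every $A>\sigma(G)$.
\end{proof}

\section{Constructing fundamental groups}\label{sec:many}

Let $F$ be the free group on $a,b$, and put
\[
w_1=a,\qquad w_2=b,\qquad w_3=ab,\qquad w_4=ab^{-1}.
\]
Let $\TT$ be the Cayley tree of~$F$. We call the axes of the conjugates of
the~$w_j$ \emph{lines}. By inspection, any two edges at a vertex of~$\TT$
lie on exactly one common line.

A \emph{cut} is a partition of $\partial\TT$ into two nonempty clopen sets.
Its \emph{weight} is the number of lines having one end in each set. Every
edge of~$\TT$ defines a cut. The following lemma is an elementary case of
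the rigidity of line patterns studied in~\cite{CM}.

\begin{lemma}\label{lem:cut}
Every cut has weight at least~$3$. Equality holds exactly for the cuts
defined by edges.
\end{lemma}

\begin{proof}
Every edge lies on three lines. Given a cut, choose a minimal nonempty
finite subtree~$Q$ such that each branch of $\TT\setminus Q$ has all its
ends in one of the two sets. If $Q$ is a vertex, the four branches are
divided either as $1+3$, and the cut is defined by an edge, or as $2+2$,
and the weight is~$4$. Otherwise, $Q$ has at least two leaves. By
minimality, the three branches at a leaf do not all belong to the same set.
So at least two lines that meet~$Q$ only at that leaf contribute to the
weight, which is therefore at least~$4$.
\end{proof}

Let $K\subset F$ be a subgroup of finite index~$n$. The graph
$\Theta_K=K\backslash\TT$ has $n$ vertices, which each~$w_j$ permutes by
right multiplication. For each~$j$ and each cycle~$c$ of the
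permutation~$w_j$, choose a vertex $Kg$ of~$c$ and put
$w_c=gw_j^{\lambda}g^{-1}\in K$, where $\lambda$ is the length of~$c$. The
lines are precisely the axes of the $K$-conjugates of the elements~$w_c$.
Define
\[
G_K=\big\langle K,\ (t_c)_c\ \big|\ t_c^2=1,\ [t_c,w_c]=1\big\rangle .
\]

\begin{proposition}\label{prop:rigid}
The group~$G_K$ has zero Grushko free index. If $G_K\simeq G_{K'}$, then
the graphs $\Theta_K$ and~$\Theta_{K'}$ are isomorphic.
\end{proposition}

\begin{proof}
The group~$G_K$ is obtained by amalgamating~$K$ with each group
$H_c=\langle w_c\rangle\times\langle t_c\rangle$ along $\langle w_c\rangle$.
Consider its action on the Bass--Serre tree~\cite{Se}. Elements of finite
order fix a vertex, so the nontrivial ones are the conjugates of the~$t_c$.
Edge stabilizers are torsion free, so $t_c$ fixes a single vertex, and its
centralizer is~$H_c$. Consequently, $K$ is the quotient of~$G_K$ by the
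subgroup generated by the torsion elements. The conjugates of the subgroups
$\langle w_c\rangle$ in~$K$ are the images of the centralizers of the
nontrivial torsion elements.

An isomorphism $G_K\to G_{K'}$ therefore induces an isomorphism
$\varphi:K\to K'$ matching the two families of cyclic subgroups. Both
groups act freely and cocompactly on~$\TT$, so $\varphi$ induces a
$\varphi$-equivariant homeomorphism of~$\partial\TT$. This homeomorphism
permutes the pairs of ends of lines, and hence preserves weights. By
Lemma~\ref{lem:cut}, it permutes the sides of the cuts defined by edges,
that is, the oriented edges of~$\TT$. It respects complements and
inclusions of these sides, and they determine the incidence of edges. We
obtain a $\varphi$-equivariant automorphism of~$\TT$, which descends to an
isomorphism $\Theta_K\to\Theta_{K'}$.

Suppose now that $G_K=H*\Z$. Each $t_c$ lies in a conjugate of~$H$, and so
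does its centralizer. Killing the torsion gives $K=\overline H*\langle
s\rangle$, with $s$ of infinite order and every~$w_c$ conjugate
into~$\overline H$. Add~$s$ to a basis of~$\overline H$, and consider the
Cayley tree of~$K$ for this basis. Its boundary is equivariantly identified
with~$\partial\TT$. No axis of a conjugate of a~$w_c$ contains an edge
labeled~$s$. Such an edge defines a cut of weight zero, contrary to
Lemma~\ref{lem:cut}.
\end{proof}

\begin{proposition}\label{prop:small}
For every sufficiently large integer~$L$, there is a normal subgroup
$N_L\subset F$ of index at most $e^{11L}$ such that
\[
\sigma(G_K)\le74\,\frac{[F:K]}{L^2}
\]
for every finite index subgroup $K\subset N_L$.
\end{proposition}

\begin{proof}
Let $K\subset F$ have index~$n$, and assume for now that the length of
every cycle~$c$ is divisible by~$2^L$. We build a complex~$X_K$ by
attaching annuli to~$\Theta_K$. Each annulus is made of two truncated
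combinatorial horoballs, in the spirit of~\cite{GM}.

Let $c$ be a cycle of~$w_j$, of length~$\lambda$, with chosen vertex~$v$.
For $0\le i\le2L$, put $d(i)=\min(i,2L-i)$. The $i$-th \emph{row} is a
circle whose vertices are indexed, in cyclic order, by the multiples
of~$2^{d(i)}$ in $\Z/\lambda\Z$. Join the vertices of consecutive rows that
have the same index by \emph{vertical} edges, and fill in the resulting
pentagons. This gives an annulus made of fewer than $2\lambda$ pentagons.
Attach each of the rows $0$ and~$2L$ to~$\Theta_K$ along the closed path
that starts at~$v$ and reads $w_j^\lambda$, sending the vertex of index~$s$
to $vw_j^s$. The vertical edges of index~$0$ now form a loop~$t_c$ of
length~$2L$. Attach a disk along~$t_c^2$. Doing this for all~$c$ yields a
finite cell complex~$X_K$ with fundamental group~$G_K$.

\smallskip
As in~\cite{BBB}, give every edge length~$1$ and make every $2$-cell a round
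hemisphere. After subdivision, $X_K$ is a piecewise smooth $2$-complex. A
cell of perimeter~$\ell$ has area $\ell^2/2\pi$. There are at most $8n$
pentagons, whose attaching paths have length at most~$7$, and at most
$4n/2^L$ disks, of perimeter~$4L$. Since $L^2/2^L\le9/8$,
\begin{equation}\label{eq:areaXK}
\area(X_K)\le\frac{392\,n+72\,n}{2\pi}\le74\,n .
\end{equation}
An arc that crosses a hemisphere can be pushed to its boundary without
getting longer. So $\sys(X_K)\ge L$ provided that every closed edge path
with fewer than~$L$ edges is contractible.

\smallskip
Let $\beta$ be such a path. Either it avoids the middle rows of all the
annuli, or it avoids~$\Theta_K$ and stays inside one annulus. In both cases,
it can be pushed vertically into~$\Theta_K$. This collapses the vertical
edges, and turns an edge of the $i$-th row over a cycle of~$w_j$ into a path
reading $w_j^{\pm2^{d(i)}}$. Thus $\beta$ is freely homotopic to a closed
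path in~$\Theta_K$ reading a word $w(\beta)$ of length at most $L2^{L+1}$.

This word is determined by a code that does not involve~$K$. The code first
records whether $\beta$ starts in~$\Theta_K$ or in a row, and in the latter
case the pair~$(j,i)$. There are at most $8L$ possibilities. It then records
the successive moves. In~$\Theta_K$, a move follows one of the four letters
$a^{\pm1},b^{\pm1}$, or enters an annulus of one of four types at one of two
ends. In a row, a move goes forward, backward, up or down. So there are at
most $8L\cdot12^L$ codes with fewer than~$L$ moves. Let $E_L$ be the set of
nontrivial elements of~$F$ represented by the words of these codes. The sum
of their lengths is at most $16L^2\,24^L$.

\smallskip
We separate $E_L$ from the identity by the usual congruence argument,
see~\cite{BR}. Embed~$F$ in $\mathrm{SL}_2(\Z)$ by means of Sanov's matrices
\[
a\mapsto\begin{pmatrix}1&2\\0&1\end{pmatrix},\qquad
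b\mapsto\begin{pmatrix}1&0\\2&1\end{pmatrix}.
\]
If $g\ne1$ has length~$\ell$, then $g-I$ has a nonzero entry of absolute
value at most $3^\ell+1\le4^\ell$. Choose such an entry for each $g\in E_L$,
and let $\Pi$ be their product. Then $\log|\Pi|=O(L^2\,24^L)$. By
Chebyshev's estimate, the product of the primes up to~$x$ grows at least
exponentially in~$x$. So some prime $p=O(L^2\,24^L)$ does not divide~$\Pi$.
Define $N_L$ as the kernel of
\[
F\to\mathrm{SL}_2(\Z/p\Z)\times(\Z/2^L\Z)^2,
\]
where the second component is the abelianization reduced modulo~$2^L$. Then
$N_L\cap E_L=\emptyset$. The index of~$N_L$ is at most $4^Lp^3$, which is
less than $e^{11L}$ for large~$L$ because $4\cdot24^3<e^{11}$.

Let $K\subset N_L$. Each~$w_j$ has order~$2^L$ in $(\Z/2^L\Z)^2$, so all
cycle lengths are divisible by~$2^L$, and $X_K$ is defined. For $\beta$ as
above, $w(\beta)$ lies in a conjugate of~$K$, hence in~$N_L$. It also lies
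in $E_L\cup\{1\}$, so it is trivial and $\beta$ is contractible. Thus
$\sys(X_K)\ge L$, and \eqref{eq:areaXK} finishes the proof.
\end{proof}

\section{Main results}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{th:two}]
Taking $R=\frac12\sys(X)$ in Theorem~\ref{th:ball}, we find that
$\area(X)\ge\frac12\sys(X)^2$ for every piecewise flat $2$-complex~$X$ with
fundamental group~$G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:kappa}]
By \cite[\S2.2]{BBB}, $\kappa(G)$ is at most six times the sum of the
lengths of the relators in any finite presentation of~$G$. Apply this to
the presentation of Theorem~\ref{th:pres}, and note that
$6\cdot4\cdot136=3264$.
\end{proof}

\begin{remark}
The order of magnitude in Theorem~\ref{th:kappa} cannot be improved. The
fundamental group of the closed orientable surface of genus $g\ge2$
satisfies $\kappa\ge\frac43g$ by \cite[\S2.1]{BBB}, and
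$\sigma=O(g/\log^2g)$ by~\cite{BS}.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{th:count}]
We begin with the upper bound. Put $N=\lfloor136\,T\log^2(1+1000T)\rfloor$.
By Theorem~\ref{th:pres}, a group with $\sigma(G)\le T$ has a presentation
with $N$ relators of length at most~$4$, some of which may be empty. At most
$4N$ generators occur in them. Adding or deleting unused generators does
not affect the unfree factor, so we may assume that there are exactly $4N$
generators. There are at most $(8N+1)^{4N}$ such presentations. Hence
\[
\log\NN(T)\le4N\log(8N+1)=(544+o(1))\,T\log^3T .
\]

For the lower bound, let $T$ be large and put
\[
L=\Big\lfloor\frac{\log T}{22}\Big\rfloor,\qquad m=[F:N_L],\qquad
d=\Big\lfloor\frac{TL^2}{74\,m}\Big\rfloor,\qquad n=md .
\]
Then $m\le\sqrt T\le d$ and $n=(1+o(1))\,TL^2/74$. By
Propositions~\ref{prop:rigid} and~\ref{prop:small}, for each subgroup~$K$
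of index~$d$ in~$N_L$, the group~$G_K$ has zero Grushko free index and
satisfies $\sigma(G_K)\le T$.

The group~$N_L$ is free of rank $m+1$. Let its first generator act on
$\Z/d\Z$ by adding~$1$, and let the others act by arbitrary permutations.
The stabilizer of~$0$ determines such an action. So $N_L$ has at least
$(d!)^m$ subgroups of index~$d$.

A subgroup~$K$ is determined by the graph~$\Theta_K$ together with a base
vertex and, on each of the $2n$ edges, an orientation and a letter $a$
or~$b$. By Proposition~\ref{prop:rigid}, at most $n\,16^n$ of our subgroups
give groups~$G_K$ in any one isomorphism class. Therefore
\begin{align*}
\log\NN_0(T)&\ge n(\log d-1)-n\log16-\log n\\
&\ge\Big(\frac1{2\cdot74\cdot22^2}-o(1)\Big)\,T\log^3T .
\end{align*}
Since $2\cdot74\cdot22^2<10^5$, the theorem follows.
\end{proof}

Theorem~\ref{th:pres} also makes quantitative two examples in~\cite{RS},
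where the systolic area is shown to tend to infinity.

\begin{corollary}
There is a constant $c>0$ such that, for all sufficiently large~$n$,
\begin{enumerate}
\item[(i)] $\sigma(G)\ge c\,n/\log^2n$ if $G$ is a free product of $n$
unfree finitely presentable groups;
\item[(ii)] $\sigma(G)\ge c\log n/(\log\log n)^2$ if the torsion subgroup
of $H_1(G;\Z)$ has order~$n$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $N$ be the number of relators in Theorem~\ref{th:pres}. The unfree
factor of~$G$ is generated by $4N$ elements. In case~(i), Grushko's theorem
then gives $n\le4N$. In case~(ii), we argue as in \cite[\S2.3]{BBB}. The
integer~$n$ divides a nonzero minor of the abelianized relation matrix,
whose rows have norm at most~$4$. Hadamard's inequality gives $n\le4^N$.
Both estimates now follow from the bound on~$N$.
\end{proof}

\begin{example}
Together with the upper bound of~\cite{BBB}, part~(ii) gives
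\[
c\,\frac{\log n}{(\log\log n)^2}\le\sigma(\Z/n\Z)\le1.43\log_2n
\]
for large~$n$. The exact order of growth remains to be found.
\end{example}

\appendix
\section{Piecewise linear approximation}

\begin{lemma}\label{lem:PL}
Let $\phi$ be a $1$-Lipschitz function on a piecewise flat
$2$-complex~$X$, and let $\eta>0$. There is a function~$f$, affine on the
simplices of a linear subdivision of~$X$, such that
\[
|f-\phi|\le\eta\qquad\text{and}\qquad
\int_X\max\big(|\nabla f|-1,\,0\big)\,d\!\area\le\eta .
\]
\end{lemma}

\begin{proof}
Divide each edge into $q$ equal segments, and each triangle into $q^2$
triangles similar to it. Let $f_q$ be the piecewise affine function that
agrees with~$\phi$ at the vertices. Then $f_q\to\phi$ uniformly. The small
triangles have finitely many shapes, so the gradients $\nabla f_q$ are
uniformly bounded.

Almost every point~$z$ is interior to a small triangle for every~$q$ and,
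by Rademacher's theorem, is a point of differentiability of~$\phi$. On the
small triangle containing such a point, $\phi$ differs from its first order
approximation at~$z$ by $o(1/q)$. Hence $\nabla f_q(z)\to\nabla\phi(z)$, a
vector of norm at most~$1$. By dominated convergence, $f=f_q$ has the
required properties for large~$q$.
\end{proof}

\end{document}
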